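# Szemerédi's theorem along $\lfloor n^{\log\log n}\rfloor$, and a conjecture of Frantzikinakis, Johnson, Lesigne and Wierdl

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *system* is an invertible measure-preserving transformation $T$ of a standard probability space. Call $a:\mathbb N\to\mathbb Z$ **$\ell$-good** if, for all systems, all integers $k_j$ and all bounded $f_j$,

$$\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{j=1}^\ell T^{k_ja(n)}f_j=\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{j=1}^\ell T^{k_jn}f_j\quad\text{in }L^2. \tag{1}$$

By Furstenberg's theorem [Fu], every set of positive upper density then contains a nontrivial progression $m,m+a(n),\dots,m+\ell a(n)$.

Frantzikinakis [Fr16] asked for a Hardy field sequence of superpolynomial growth that is good for multiple recurrence and convergence. He suggested $\lfloor n^{\log\log n}\rfloor$, for which even $\ell=2$ was unknown, both for weakly mixing systems and for nilsystems.

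**Theorem 1.** *The sequence $\lfloor n^{\log\log n}\rfloor$, $n\ge3$, is $\ell$-good for every $\ell$.*

Call $a$ **$\ell$-step equidistributed** if $\psi(a(n))$ has the same Cesàro mean as $\psi(n)$ for every $\ell$-step nilsequence $\psi$. We deduce Theorem 1 from the following conjecture of Frantzikinakis, Johnson, Lesigne and Wierdl [FJLW], in the form stated in [FK, Conjecture 1].

**Theorem 2.** *Every $\ell$-step equidistributed sequence is $\ell$-good.*

The converse is known [FK]. The same method gives the following.

**Theorem 3.** *(a) If $a$ is $1$-step equidistributed, then (1) holds for every $\ell$ in every weakly mixing system.*

*(b) Suppose that $\frac1N\sum_{n\le N}e(\sum_j\theta_ja_j(n))\to0$ for all $\theta\in\mathbb R^\ell\setminus\mathbb Z^\ell$. Then $\frac1N\sum_{n\le N}\prod_jT^{a_j(n)}f_j\to\prod_j\int f_j$ in $L^2$, in every ergodic system.*

### Previous results and consequences

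**Superpolynomial sequences.** Identity (1) was known for large classes of Hardy sequences of polynomial growth [Fr10]. For $G_c(n)=n^{\log^cn}$, $0<c<1/2$, equidistribution modulo one goes back to Karatsuba [Ka71] and Brüdern–Perelli [BP]. Ferré Moragues and Koutsogiannis [FMK] proved joint equidistribution of the shifts of $G_c$. Daskalakis, Mirek and Wierdl [DMW] proved pointwise convergence for $\ell=1$ and $c<1/7$. For mixing systems, (1) for such sequences follows from the solution of Rokhlin's problem in [OA].

By [FMK, Proposition 4.1], Theorem 3(a) applies to $\lfloor G_c(n)\rfloor$, and Theorem 3(b) applies to any family of distinct shifts of it.

**General criteria.** Theorem 2 and Theorem 3(b) were proved in [FK] and [Fr23], respectively, under the extra hypothesis that a Host–Kra seminorm controls the averages. We remove that hypothesis. In [FK], the unconditional Theorem 2 is described as "widely open even for $\ell=2$".

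**Random differences.** Select each $n$ independently with probability $\sigma_n$, where $\sigma_n$ decreases and $n\sigma_n\to\infty$. Almost surely the resulting sequence is $\ell$-step equidistributed for all $\ell$ [Fr09]. By Theorem 2, *it is almost surely $\ell$-good for all $\ell$*. This settles the infinite, single-transformation form of the random differences conjecture [FLW]. For the related finite problem with $k$-term progressions, the best known densities are $n^{-2/k+o(1)}$ [BC] and $n^{-c/\log\log k}$ [Da].

We claim no new bound for that finite problem. We also do not prove (1) for $\lfloor G_c(n)\rfloor$ in all systems.

### Method

The idea taken from [FMK] is to apply Vinogradov–Karatsuba estimates at an order that grows with $n$, so that the local data of the sequence become jointly equidistributed. Section 5 applies this idea to Taylor coefficients along progressions. Sections 2–4 use joinings where van der Corput's method fails.

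We also use Austin's sated extensions [Au] and ideas from the group configuration and stabilizer theorems of model theory. The use of arrays of pairwise independent joinings is in the spirit of work on Rokhlin's problem, including [OA], but no result of [OA] is used. Section 5 adapts the device, due to Gowers and to Green and Tao, of simplifying polynomial orbits on subprogressions.

## 2. The main ergodic theorem

Write $e(t)=e^{2\pi it}$, and write $\operatorname{Mean}$ for the Cesàro mean. Factors are identified with invariant $\sigma$-algebras, and $f\perp B$ means $\mathbb E(f|B)=0$.

Call a factor $B$ of $X$ *closed* if the extension $X\to B$ is weakly mixing. This means that $\operatorname{Mean}_n\|\mathbb E(f\,T^ng|B)\|_2^2=0$ for bounded $f,g$ with $f\perp B$. We use three standard facts, which do not require ergodicity (see [Fu], [KL]).

* **(W1)** Weak mixing of extensions is preserved by composition, by passing to intermediate factors, and by base change $X\times_BY\to Y$.
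* **(W2)** Every factor $B$ lies in a closed factor $\overline B$ that is distal over $B$.
* **(W3)** Inside any system, a weakly mixing extension and a distal extension of $B$ are independent over $B$.

A sequence $\nu_N$ of probability measures on $\mathbb Z^r$ is *admissible* if, for some integer $d_0\ge1$,

$$\mathbb E_v\,e(\theta(v_i-v_j))\to0\qquad(i\ne j,\ d_0\theta\notin\mathbb Z).$$

Here $\mathbb E_v$ denotes integration against $\nu_N$. Subsequences and coordinate projections remain admissible. If $U$ is unitary and $c(n)=\langle U^nf,g\rangle$ is nonnegative, the spectral theorem gives

$$\limsup_N\mathbb E_v\,c(v_i-v_j)\le d_0\operatorname{Mean}c. \tag{2}$$

Indeed, only the $d_0$-periodic part of $c$ contributes, and its values are the means of $c$ on residue classes. In particular, $|v_i-v_j|\to\infty$ in probability.

**Theorem 4.** *Let $\nu_N$ be admissible, let $B$ be closed in $X$, and let $f_1,\dots,f_r$ be bounded, with some $f_i\perp B$. Then*

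$$\mathbb E_v\Big\|\mathbb E\Big(\prod_jT^{v_j}f_j\,\Big|\,B\Big)\Big\|_2\to0 .$$

### Deduction of Theorems 2 and 3

For Theorem 2, we may assume that $X$ is ergodic and that the $k_j$ are distinct and nonzero. The spectral theorem handles $\ell=1$, so let $\ell\ge2$.

Let $Z$ be the $\ell$-step Host–Kra factor. It is an inverse limit of $\ell$-step nilsystems [HK], so the hypothesis gives (1) for $Z$-measurable functions. It remains to show that the left side of (1) vanishes when some $f_i\perp Z$.

Put $r=2\ell$. Let $\nu_N$ be the law of $((k_ja(n))_j,(k_ja(n'))_j)$ for independent uniform $n,n'\le N$. This sequence is admissible. Let $\lambda$ be a subsequential limit of the laws of $(T^{v_1}x,\dots,T^{v_r}x)$. Let $\lambda'$ be the corresponding limit joining for $a(n)=n$. The two joinings agree on $Z^r$. Squared norms of our averages are integrals against these laws, so it suffices to prove $\lambda=\lambda'$.

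The right side of (1) has norm $O(\|f_i\|_{U^\ell})$ for each $i$ ([HK], [Le]). Also, $f\perp Z$ implies $\operatorname{Mean}_h\|f\,T^h\bar f\|_{U^\ell}=0$. The mean ergodic theorem therefore gives:

> $(*)$ If some $f_i\perp Z$, then $f_1\otimes\dots\otimes f_r$ is orthogonal to the invariant functions in $L^2(\lambda')$.

Thus $\lambda'$ is relatively independent over $Z^r$, and its invariant functions are $Z^r$-measurable.

Now climb the distal tower from $Z$ to $\overline Z$. Suppose $\lambda=\lambda'$ on $Y^r$, and let $Y'=Y\times_\sigma K/K_0$ be the next isometric extension. Convolve $\lambda|_{Y'^r}$ along the fibres with a continuous, conjugation-invariant probability density on $K^r$. The result is invariant and has bounded density with respect to $\lambda'$. This density is invariant, hence $Z^r$-measurable, hence equal to $1$. Using an approximate identity gives $\lambda=\lambda'$ on $Y'^r$.

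Equality passes to inverse limits, so it holds on $\overline Z^{\,r}$. By Theorem 4 it holds on $X^r$.

For Theorem 3(b), use the same proof with $v=((a_j(n))_j,(a_j(n'))_j)$, with $Z$ the Kronecker factor, and with $\lambda'$ the product measure, for which $(*)$ is classical. Theorem 3(a) follows from Theorem 4 with $B$ trivial and the measures $\nu_N$ above. ∎

## 3. Linear relations in bundles of groups

We first prove an algebraic case of Theorem 4. Section 4 reduces the general case to it.

A *bundle* over $(B,\mu,T)$ is a Borel family $\Gamma=(\Gamma_b)$ of countable abelian groups, with Borel isomorphisms $T:\Gamma_b\to\Gamma_{Tb}$. Sub-bundles are $T$-invariant, homomorphisms act fibrewise and commute with $T$, and null sets of $B$ are ignored. A section may be defined on only part of $B$. For a section $\gamma$, put

$$\gamma^n(b)=T^{-n}\gamma(T^nb)\in\Gamma_b .$$

The union of the invariant subsets with finite fibres is a sub-bundle $\Gamma^{\rm fin}$. Call $\Gamma$ *aperiodic* if $\Gamma^{\rm fin}=0$. By the mean ergodic theorem for $\mu\times$ counting measure, this is equivalent to

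$$\operatorname{Mean}_n\mu\{\gamma^n=\gamma'\}=0\quad\text{for all nowhere zero sections }\gamma,\gamma'. \tag{3}$$

It suffices to test (3) on countably many sections covering $\Gamma\setminus0$. So aperiodicity survives extension of the base, and restriction to almost every ergodic component.

**Proposition 5.** *Let $\Gamma$ be aperiodic and $\nu_N$ admissible. Let $\gamma_1,\dots,\gamma_r$ be sections, one of which is nowhere zero. Then the event*

$$\mathcal R=\Big\{(v,b):\sum_j\gamma_j^{v_j}(b)=0\Big\}$$

*has $\nu_N\times\mu$-probability tending to $0$.*

*Proof.* For $r\le2$, use (2) and (3). Let $r\ge3$, assume the result for $r-1$, and suppose it fails for $r$. By dominated convergence, we may take $B$ ergodic.

Write $b_j=T^{v_j}b$. Along a subsequence, the law of $(b_1,\dots,b_r)$ restricted to $\mathcal R$ converges on rectangles to a nonzero measure $\rho$. By (2), its two-coordinate marginals are at most $d_0\,\mu\times\mu$.

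**Step 1: irreducibility.** Let $A_j$ be the domain of $\gamma_j$, and fix $0<\delta<\rho(B^r)/r$. Repeatedly delete from each $A_j$ the points where the $j$th marginal of the remaining measure has density below $\delta$. The total mass lost is at most $r\delta$. So we may assume that each marginal has density at least $\delta$ on $A_j$.

Over an ergodic extension of $B$, call a tuple of sets $A_j'\subset A_j$ a *block* if, on $\mathcal R$ and up to probability $o(1)$, the conditions $b_j\in A'_j$ are all true or all false. Blocks form a Boolean algebra. By (2), they satisfy

$$\delta\mu(A_i')\le d_0\,\mu(A_i')\mu(A_j')\qquad(i\ne j).$$

Hence there are at most $d_0/\delta$ atoms. Pass to an ergodic extension with the largest possible number of atoms, and restrict the $\gamma_j$ to one atom. The probability of $\mathcal R$ stays bounded below, and no further ergodic extension has a nontrivial block.

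Replace $\Gamma$ by the nonzero sub-bundle generated by the $\gamma_j$. Over every ergodic extension we now have:

> **(I)** If a sub-bundle $\Gamma'$ contains some $\gamma_i$ on a set of positive measure, and $\Gamma/\Gamma'$ is aperiodic, then $\Gamma'=\Gamma$.

Indeed, the induction hypothesis in $\Gamma/\Gamma'$ shows that the sets $\{\gamma_j\in\Gamma'\}$ form a block.

**Step 2: a ring.** Call a bundle *small* if it has no nonzero aperiodic quotient. Every homomorphism from a small bundle to an aperiodic one vanishes. Hence quotients and extensions of small bundles are small.

Sub-bundles of small bundles are also small. To see this, let $Q''\subsetneq Q'\subset Q$ with $Q'/Q''$ aperiodic. By exhaustion, choose a sub-bundle $M$ maximal subject to $M\cap Q'=Q''$. Then $(Q/M)^{\rm fin}$ meets the image of $Q'$ trivially, so it vanishes by maximality. Thus $Q$ is not small.

Call $\Gamma'\subset\Gamma$ *dense* if $\Gamma/\Gamma'$ is small. Consider homomorphisms from dense sub-bundles to $\Gamma$. Identify two of them if they agree on a dense sub-bundle; they then agree wherever both are defined. By the closure properties above, sums and compositions have dense domains. We obtain a nonzero ring $\mathcal E$. For $s\in\mathcal E$, we write $sx=y$ if some representative of $s$ sends $x$ to $y$.

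By (I), a sub-bundle containing some $\gamma_j^n$ on a set of positive measure is dense. Over any ergodic extension, this has two consequences.

* An element of $\mathcal E$ that kills some $\gamma_j^n$ on a set of positive measure is zero.
* An isomorphism between sub-bundles that sends $\gamma_1$ to $\gamma_j^n$ on a set of positive measure is a unit of $\mathcal E$.

**Step 3: many units.** Consider the random subgroup

$$R=\Big\{(x_j)\in\prod_j\Gamma_{b_j}:\sum_jT^{-v_j}x_j=0\Big\}.$$

Fix a countable shift-invariant group of sections covering $\Gamma$. Encode $R$ by recording which tuples of these sections it contains. Along a subsequence, the law of $(b_1,\dots,b_r,R)$ converges to a $T$-invariant law. Let $\rho$ now be the corresponding limit measure of $\mathcal R$, and let $k_{ij}$ be the density of its $(i,j)$ marginal.

By the induction hypothesis, in the limit every coordinate projection of $R$ is almost surely injective. So $R$ induces isomorphisms $J_{ij}$ from a subgroup of $\Gamma_{b_i}$ to a subgroup of $\Gamma_{b_j}$. Given $(b_i,b_j)$, the probability that $J_{ij}\gamma_i(b_i)=\gamma_j(b_j)$ is at least $k_{ij}(b_i,b_j)/d_0$.

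For each $j$, fix $i=i(j)\notin\{1,j\}$, with $i(1)=2$, and put

$$p_{j,n}(b)=\int k_{1i}(b,b')\,k_{ji}(T^nb,b')\,d\mu(b').$$

The supports of the functions $k_{12}(b,\cdot)$ lie in a separable measure algebra. Hence there is a set $F$ with $\rho\{b_1\in F\}>0$ such that any two of these supports with $b\in F$ overlap in positive measure. Thus $p_{1,n}>0$ on $F\cap T^{-n}F$.

Put $\alpha_i(b')=\int_Fk_{1i}(b,b')\,d\mu(b)$. The mean ergodic theorem gives

$$\operatorname{Mean}_n\int_{F\cap T^{-n}F}p_{1,n}=\int\alpha_2^2>0, \tag{4}$$

$$\operatorname{Mean}_m(1_Fp_{j,-m})(T^mb_j)=\int\alpha_i(b')k_{ji}(b_j,b')\,d\mu(b'). \tag{5}$$

For $\rho$-almost every tuple with $b_1\in F$, we have $\alpha_i(b_i)>0$. Consequently, (5) is positive for almost every such tuple.

Given $b$, sample $b'\sim\mu$. Independently sample $J_{1i}$ conditioned on $(b_1,b_i)=(b,b')$, and $J'_{ji}$ conditioned on $(b_j,b_i)=(T^nb,b')$. Where a conditioning density vanishes, use the map between zero subgroups. This defines an extension of $B$ on which

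$$s=T^{-n}(J'_{ji})^{-1}J_{1i}$$

is an isomorphism between sub-bundles. Given $b$, it sends $\gamma_1(b)$ to $\gamma_j^n(b)$ with probability at least $p_{j,n}(b)/d_0^2$.

Take infinitely many conditionally independent samples for each $(j,n)$, and replace $B$ by a typical ergodic component of the resulting extension. Let $G\subset\mathcal E^\times$ be the countable group generated by those samples that are units. The law of large numbers for the samples holds almost surely in this component. It gives $\gamma_j^n(b)\in G\gamma_1(b)$ wherever $p_{j,n}(b)>0$. Integrating it gives

$$\sup_{s\in G}\mu\{b\in F\cap T^{-n}F:s\gamma_1(b)=\gamma_1^n(b)\}\ge d_0^{-2}\int_{F\cap T^{-n}F}p_{1,n}.$$

Define $\gamma(b)=\gamma_1^m(b)$, where $m\ge0$ is the first time that $T^mb\in F$. Then $\gamma^n(b)=\phi_n(b)\gamma(b)$ for some $\phi_n(b)\in G$, which is unique by Step 2. Uniqueness and (4) give

$$\phi_{n+m}(b)=\phi_m(T^nb)\phi_n(b),\qquad \operatorname{Mean}_n\sum_{s\in G}\mu\{\phi_n=s\}^2>0. \tag{6}$$

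By (5), the part of $\mathcal R$ on which $\gamma_j(b_j)\in G\gamma(b_j)$ for every $j$ has probability bounded below.

**Step 4: commutativity.** Consider the transformation

$$(b,b',t)\mapsto(Tb,Tb',\phi_1(b)\,t\,\phi_1(b')^{-1})$$

of $B\times B\times G$. The sum in (6) is the autocorrelation of the indicator of $\{t=1\}$. So there is a nonzero invariant function $u\in L^2$.

Let $U$ be the unitary representation of $G\times\mathbb Z$ on $L^2(B\times G)$ induced by the action $(s,n)(b',t)=(T^nb',st\phi_n(b')^{-1})$. The map $\psi(b)=u(b,\cdot,\cdot)$ satisfies

$$\psi(T^nb)=U_{(\phi_n(b),n)}\psi(b).$$

Choose $\eta\neq0$ in the essential range of $\psi$, and put

$$F'=\{b:\|\psi(b)-\eta\|<\|\eta\|/24\},\qquad S=\{g:\|U_g\eta-\eta\|<\|\eta\|/12\}.$$

The set $S$ is symmetric, and it contains $(\phi_n(b),n)$ whenever $b,T^nb\in F'$. Write elements of $G\times\mathbb Z$ as $g=(\bar g,\pi(g))$. Then $\pi(S)$ has gaps bounded by some $M$. The matrix coefficients of $U|_G$ vanish at infinity, so $S^{12}\cap\ker\pi$ is finite. Hence $\pi$ is finite-to-one on $S^6$.

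Any element of $S$ can be joined to the identity through $S$ by steps whose projections have size at most $M$. So the finite set $\Sigma=S^2\cap\pi^{-1}[-M,M]$ generates $\langle S\rangle$. Conjugation by an element of $S$ maps $\Sigma$ into the finite set $S^4\cap\pi^{-1}[-M,M]$. Thus $S$ meets only finitely many cosets of the centre of $\langle S\rangle$.

It follows that $S\subset\Sigma'S'$, where $\Sigma'\subset S$ is finite and $S'$ is the set of central elements in $S^2$. The set $\pi(S')$ also has bounded gaps. By the same joining argument, the abelian group $C=\langle S'\rangle$ is finitely generated.

For every homomorphism $L:C\to\mathbb R$, there is a real $\beta$ such that

$$L(c)=\beta\pi(c)+O(1)\qquad(c\in S'). \tag{7}$$

To see this, choose $c_n\in S'$ with $\pi(c_n)=n+O(1)$. The elements $c_nc_mc_{n+m}^{-1}$ and $cc_{\pi(c)}^{-1}$ range over finite sets. So $L(c_n)$ is additive up to a bounded error, which gives (7).

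**Step 5: contradiction.** By Step 3 and countable additivity, there are fixed $g_j\in G$ and $m_j\in\mathbb Z$ such that, with probability not tending to zero, $\mathcal R$ holds and

$$T^{m_j}b_j\in F',\qquad\gamma_j(b_j)=g_j\gamma^{m_j}(b_j)\qquad(1\le j\le r).$$

Put $b^*=T^{m_1}b_1$ and $n_j=v_j+m_j-v_1-m_1$. By Step 2, the relation becomes $\sum_jg_j\phi_{n_j}(b^*)=0$ in $\mathcal E$. Using $S\subset\Sigma'S'$, we obtain fixed units $g'_j$ and a sequence of relations

$$\sum_jg_j'\bar c_j=0,\qquad c_j\in S',\qquad|\pi(c_i)-\pi(c_j)|\to\infty\quad(i\ne j).$$

Let $A\subset\mathcal E$ be the commutative Noetherian ring generated by $\bar C$. Choose an associated prime $\mathfrak p=\operatorname{Ann}(t)$, with $0\ne t\in A$, and let $K$ be the fraction field of $A/\mathfrak p$. The right module $\sum_jg'_jA$ is finitely generated and faithful, so its tensor product with $K$ is nonzero. A nonzero linear functional on that space turns our relations into

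$$\sum_j a_j\bar c_j=0\quad\text{in }K,$$

with fixed $a_j$, not all zero.

Apply (7) to $L(c)=\log|\bar c|$, for any absolute value of $K$. If $\beta\neq0$, one term eventually dominates the sum, which is impossible. So every such $L$ is bounded on $S'$.

Hence $S'$ has finite image in $K^\times$. Indeed, since $C$ is finitely generated, discrete valuations confine this image to finitely many cosets of the algebraic constants. The constants form a finite field or a number field, and in the second case Northcott's theorem applies. It follows that $\{t\bar c:c\in S'\}$ is finite.

The sub-bundle generated by $\gamma|_{F'}$ is dense, so $t$ does not vanish on it. By ergodicity, there are a set $F''\subset F'$ of positive measure and an integer combination $w$ of elements of $\bar S$ such that $y=tw\gamma$ is defined and nowhere zero on $F''$. For $b,T^nb\in F''$,

$$y^n(b)=tw\phi_n(b)\gamma(b).$$

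Since $t$ commutes with $\bar S$, the element $tw\phi_n(b)$ lies in a fixed finite subset of $\mathcal E$. So on $F''\cap T^{-n}F''$, the section $y^n$ takes its values among finitely many fixed sections. As $\operatorname{Mean}_n\mu(F''\cap T^{-n}F'')>0$, this contradicts (3). ∎

## 4. Proof of Theorem 4

The case $r=1$ is trivial, and $r=2$ follows from (2) in $X\times_BX$. Let $r\ge3$, and assume the theorem for $r-1$.

Write $\tau_v(f_1,\dots,f_r)=\int\prod_jT^{v_j}f_j$. By passing to $X\times_BX$, it suffices to prove $\mathbb E_v|\tau_v|\to0$ under the hypotheses of the theorem.

### 4.1. Triangles

A *triangle* consists of a system $E$, a closed factor $B$, and factors $Y_1,Y_2,Y_3\supset B$ that are pairwise independent over $B$. An *extension* of it is a triangle with $\tilde E\supset E$, $\tilde B\supset B$ and $\tilde Y_\alpha\supset Y_\alpha$, such that $E$ and $\tilde B$ are independent over $B$.

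A triangle is *sated* if $\mathbb E(f|\tilde W)=\mathbb E(f|W)$ for every extension, every $f\in L^2(E)$, and each factor $W$ of the form $Y_\alpha$ or $Y_\alpha\vee Y_\beta$.

Every triangle has a sated extension, by Austin's argument [Au]. In an inverse limit of extensions, $\mathbb E(f|B_\infty)=\mathbb E(f|B_n)$ for $f\in L^2(E_n)$. Hence the limit is a triangle extending every stage. At stage $n$, bring one quantity $\|\mathbb E(f|\tilde W)\|_2$ within $2^{-n}$ of its supremum over extensions. Treat each pair $(f,W)$ infinitely often, with $f$ running through countable dense sets of all stages. The limit is then sated.

Call a factor $W\supset B$ *central* if

$$\mathbb E_v\Big\|\mathbb E\Big(\prod_kT^{v_k}F_k\,\Big|\,B\Big)\Big\|_2\to0$$

whenever the $F_k$ are bounded, one $F_i\perp W$, and another $F_j$ is $W$-measurable. By the induction hypothesis, closed factors are central.

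**Lemma 6.** *In a sated triangle, the factors $B$, $Y_\alpha$ and $Y_\alpha\vee Y_\beta$ are central.*

*Proof.* For $\beta\neq\alpha$, the extension $Y_\alpha\vee Y_\beta\to Y_\alpha$ is weakly mixing by (W1). By (W3), $\overline{Y_\alpha}$ is therefore independent of $Y_\beta$ over $B$. Satedness gives $Y_\alpha=\overline{Y_\alpha}$. By symmetry, it remains to treat $Y_2\vee Y_3$.

Construct a system $E^\square$ as follows. Given $b\in B$, choose $y_0,y_1\in Y_2$ and $z_0,z_1\in Y_3$ independently over $b$. Then independently choose points $\omega_{pq}\in E$ over $(y_p,z_q)$, for $p,q\in\{0,1\}$. Let $E_{pq}$ denote the four coordinate factors, and identify $E$ with $E_{00}$.

The factors $Y_1\vee E_{11}$, $E_{01}\vee E_{11}$ and $E_{10}\vee E_{11}$ are pairwise independent over $E_{11}$. Each is weakly mixing over $E_{11}$, because $B$, $Y_3$ and $Y_2$ are closed. The same is true of $E_{00}\vee E_{11}=E\times_BE$. By (W1) and (W3), the following is an extension of our triangle:

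$$\tilde B=\overline{E_{11}},\qquad\tilde Y_1=Y_1\vee\tilde B,\qquad\tilde Y_2=E_{01}\vee\tilde B,\qquad\tilde Y_3=E_{10}\vee\tilde B.$$

Put $F^\square=F(\omega_{00})\overline{F(\omega_{01})F(\omega_{10})}F(\omega_{11})$. If $F_i\perp Y_2\vee Y_3$, satedness gives $F_i(\omega_{00})\perp\tilde Y_2\vee\tilde Y_3$. Hence $F_i^\square\perp\tilde B$.

By approximation, we may take $F_j=gh$, where $g$ is $Y_2$-measurable, $h$ is $Y_3$-measurable, and $|g|,|h|\le1$. Two applications of Cauchy–Schwarz give

$$\Big\|\mathbb E\Big(\prod_kT^{v_k}F_k\,\Big|\,B\Big)\Big\|_4^4\le\int_{E^\square}\prod_{k\ne j}T^{v_k}F_k^\square .$$

The average of the right side tends to zero by the induction hypothesis. ∎

### 4.2. A counterexample yields a triangle

Suppose $B_0$ is closed in $X$, $f_1\perp B_0$, and $\mathbb E_v|\tau_v(f_1,\dots,f_r)|$ has a positive limit along a subsequence. Since $B_0$ is central, we may assume that all $f_j\perp B_0$. Choose $|c_v|=1$ with $c_v\tau_v=|\tau_v|$.

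Let $E$ be a limit of the laws of $(c_v,T^{v_1}x,\dots,T^{v_r}x)$. Write its coordinates as $(c,x_1,\dots,x_r)$, with $T$ fixing $c$, and let $X_j$ be the factor generated by $x_j$. Let $D$ be generated by $c$ and the $r$ copies of $B_0$. By centrality of $B_0$, any $r-1$ of the factors $X_j\vee D$ are independent over $D$, and each is a base change of $X\to B_0$. By (W1) and (W3),

$$B=\overline{D\vee X_4\vee\dots\vee X_r},\qquad Y_\alpha=X_\alpha\vee B\quad(\alpha=1,2,3)$$

is a triangle, and $f_2(x_2)\perp B$.

Put $g=c\prod_{j\ge2}f_j(x_j)$ and $f=\mathbb E(g|X_1)$. Then $f\neq0$, since $\int ff_1>0$. Set $F_1=\bar g$, and $F_j=f_j(x_1)$ for $j\ge2$. We have

$$\mathbb E_v\,c_v\tau_v(F_1,\dots,F_r)=\mathbb E_v\,c_v\tau_v(\bar f,f_2,\dots,f_r)\to\|f\|_2^2>0. \tag{8}$$

Here $F_1\perp B$ is $Y_2\vee Y_3$-measurable, and the other $F_j$ are $Y_1$-measurable. These properties survive extension, so we may assume the triangle is sated.

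### 4.3. Passing to fibres

Let $\mu_b$ be the disintegration of $E$ over $B$. Put $b_j=T^{v_j}b$ and $\lambda=(T^{v_1},\dots,T^{v_r})_*\mu_b$. In compact metric models, pass to a limit of the law of $(b_1,\dots,b_r,\lambda)$.

Write $\tau(h_1,\dots,h_r)=\int\bigotimes_jh_j\,d\lambda$. The averaged marginals are fixed. So, by $L^1$ approximation, these variables converge in law for all bounded measurable $h_j$, jointly with measurable functions of the individual $b_j$. Testing on countable dense families shows that almost surely:

1. The measure $\lambda$ is a coupling of the spaces $E^j=(E,\mu_{b_j})$.
2. The three $\sigma$-algebras $Y_\alpha^{\otimes r}$ are pairwise independent under $\lambda$.
3. Let $P$ be the integral, or the conditional expectation $P_\alpha$ onto $Y_\alpha$, or the conditional expectation $P_{\alpha\beta}$ onto $Y_\alpha\vee Y_\beta$. Applying $P$ to one argument of $\tau$ has the same effect as applying it to all arguments.

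Property 3 is Lemma 6. It implies that any $r-1$ coordinates of $\lambda$ are independent. By (8), $\tau(F_1,\dots,F_r)\ne0$ with positive probability.

Call $\chi$ a *character* of $(E,\mu_b)$ if $\chi=\chi'\chi''$, where $\chi,\chi',\chi''$ have modulus one and are measurable with respect to $Y_1,Y_2,Y_3$, respectively.

**Lemma 7.** *Almost surely, if $\tau(F_1,\dots,F_r)\ne0$, then $\tau(\chi_1,\dots,\chi_r)\ne0$ for some characters $\chi_j$ of $E^j$, with $\chi_1$ nonconstant.*

*Proof.* A *dual function* on $E^j$ is a function $\mathbb E_\lambda(\prod_{i\ne j}h_i\,|\,E^j)$ with bounded inputs $h_i$. Let $H^j$ be the closed span of the dual functions. We omit $j$ when it is fixed.

By property 3, applying $P$ to a dual function is the same as applying it to any one input. There are at least two inputs, so the projections $P$ preserve $H$ and commute on it. Put $K_1=P_1P_{23}H$, and define $K_2,K_3$ symmetrically.

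*First, $K_1\subset K_2\otimes K_3$.* By property 2, a dual function whose inputs are products of $Y_2$-measurable and $Y_3$-measurable functions is the product of the two corresponding duals. Hence

$$K_1\subset P_{23}H\subset P_2H\otimes P_3H.$$

If $g\in P_2H\ominus K_2$, then $P_{13}g=0$. So $gh\perp K_1$ for every bounded $Y_3$-measurable $h$. The symmetric argument completes the claim.

Let $Z_\alpha\subset Y_\alpha$ be the $\sigma$-algebra generated by $K_\alpha$. Each $Z_\alpha$ lies in the join of the other two.

Any dual function with a $Z_1$-measurable input lies in $K_1$. So if one argument of $\tau$ lies in $K_1$, the others may be conditioned on $Z_1$ without changing the value. It follows that $K_1$ is the closed span of the duals whose inputs are all $Z_1$-measurable.

*Next, $K_1$ is spanned by characters.* Let $x,y,z$ be coordinates generating $Z_1,Z_2,Z_3$. They are pairwise independent, and any two determine the third. So almost every $y$ defines a measure isomorphism $u_y:x\mapsto z$. Put $V_{y,y'}=u_{y'}^{-1}u_y$.

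By property 2, for almost every $\mathbf y=(y^1,\dots,y^r)$ the map $\prod_ju_{y^j}$ sends the law of $\mathbf x$ to the law of $\mathbf z$. Hence, for any coupling $(\mathbf y,\mathbf y')$ of two copies of $\mathbf y$, the map $\prod_jV_{y^j,y'^j}$ almost surely preserves the law of $\mathbf x$.

Choose the copies to agree outside $\{i,j\}$, and to be conditionally independent given those common coordinates. Then $y^j$ and $y'^j$ are independent. So, for each $i\ne j$, almost every $V_{y,y'}$ is the $j$th coordinate of a symmetry of $\mathbf x$ that moves only coordinates $i$ and $j$. In particular, it preserves $K_1^j$.

Take two such symmetries, with different indices $i$. Their commutator moves only coordinate $j$, so it fixes every dual function spanning $K_1^j$. Therefore the $V_{y,y'}$, for $(y,y')$ in a conull set, commute on $K_1^j$.

Fix a typical $y'$. For bounded $\varphi$, consider the operator

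$$h\mapsto\int\varphi(y)\,h\circ V_{y,y'}\,dy .$$

For fixed $x$, the map $y\mapsto z$ is a measure isomorphism. So this operator has a bounded kernel and is compact. On $K_1$, these operators are normal, commute with the $V_{y,y'}$, and have no common kernel. Hence $K_1$ is spanned by joint eigenfunctions of the $V_{y,y'}$. Such an eigenfunction satisfies

$$\chi(u_{y'}^{-1}z)=c(y)\chi(x),\qquad|c(y)|=1.$$

Since $x$ and $z$ are independent, $|\chi|$ is constant. So $\chi$ is a multiple of a character.

*Conclusion.* Let $h$ be the dual of $F_2,\dots,F_r$. Then $P_{23}h\in K_1^1$ pairs nontrivially with the mean-zero function $F_1$. So $K_1^1$ contains a nonconstant character $\chi_1$, and $\tau(\chi_1,h_2,\dots,h_r)\neq0$ for some bounded $h_j$. Every dual with input $\chi_1$ lies in the corresponding $K_1^j$. We can therefore replace the $h_j$ by characters, one at a time, keeping the value nonzero. ∎

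Let $\Gamma_b$ be the group of characters of $(E,\mu_b)$ modulo constants. If $\chi=\chi'\chi''$, pairwise independence gives

$$\int\chi=\chi'\int\chi''=\chi''\int\chi' .$$

So a nonconstant character has mean zero. Distinct classes are therefore orthogonal, and $\Gamma_b$ is countable. By the Lusin–Novikov theorem, these groups form a bundle covered by countably many measurable sections.

If a nowhere zero section $\gamma$ is represented by $\chi$, extended by zero outside its domain, then $\chi\perp B$. For two such sections,

$$\mu\{\gamma^n=\gamma'\}=\|\mathbb E(T^n\chi\cdot\overline{\chi'}\,|B)\|_2^2 .$$

Since $B$ is closed, $\Gamma$ is aperiodic.

By Lemma 7 and countability, there are sections $\gamma_j$, with $\gamma_1$ nowhere zero, whose representatives satisfy $\mathbb E|\tau(\chi_1,\dots,\chi_r)|>0$. By orthogonality, this expectation is the limiting probability that $\sum_j\gamma_j^{v_j}(b)=0$. This contradicts Proposition 5 and proves Theorem 4. ∎

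## 5. Vinogradov's method on nilmanifolds

Let $a(t)=t^{\log\log t}$. By Theorem 2, it remains to show that $\lfloor a(n)\rfloor$ is $\ell$-step equidistributed for every $\ell$.

Let $N\to\infty$, and let $k\asymp\log\log N$ be an integer. A *scale* is a number between $N^{k^{-O(1)}}$ and $N$. Every scale eventually exceeds $\exp(k^{O(1)})N^{2^{1-k}}$. Write $R\lll R'$ if $R'\ge R^{k^C}$ for a sufficiently large constant $C$. Lengths are rounded to integers, and $[L]=\{1,\dots,L\}$.

Let $\|\cdot\|$ denote the distance to $\mathbb Z$. Call $\theta$

* *$R$-irrational* if $\|h\theta\|\ge R^{-2}$ for all integers $1\le h\le R$;
* *$(R,L,d)$-minor* if $\|h\theta\|>RL^{-d}$ for all integers $1\le h\le R$.

**Lemma 8.** *Let $f$ be a real polynomial of degree $1\le d\le k$ with leading coefficient $\theta$, and let $R,L$ be scales. If $\theta$ is $(R',L,d)$-minor for some $R'\ggg R$, then*

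$$|\mathbb E_{n\in[L]}e(f(n))|\le1/R .$$

*Moreover, $f(n)$ is $R$-irrational for all but a proportion $O(1/R)$ of $n\in[L]$.*

*Proof.* This is the Vinogradov–Korobov bilinear argument. Suppose the bound fails. Put $R_*=R^{k^9}$ and $Y=\lfloor(L/4R)^{1/2}\rfloor$. The minor condition forces $L>R_*^3$. Shifting $n$ by $xy$, we find real $\theta_j$, with $\theta_d=\theta$, such that

$$\Big|\mathbb E_{x,y\in[Y]}\,e\Big(\sum_{j=1}^d\theta_jx^jy^j\Big)\Big|\ge\frac1{2R}.$$

Take $s=k^4$. Let $J$ count the solutions in $[Y]$ of $\sum_{i\le s}(x_i^j-x_i'^j)=0$ for $1\le j\le d$. The classical explicit form of Vinogradov's mean value theorem [Ka93, Chapter VI], with $k^3$ iterations, gives

$$J\le\exp(k^{O(1)})\,Y^{2s-d(d+1)/2+2^{-k}}.$$

Apply Hölder's inequality in each variable, and bound the number of representations of each vector of power-sum differences by $J$. With $M=sY^d$, this gives

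$$(2R)^{-4s^2}\le\frac{J^2}{Y^{4s}}\prod_{j=1}^d\sum_{|u|\le sY^j}\Big|\sum_{|w|\le sY^j}e(\theta_juw)\Big|\le R\,\mathbb E_{|u|\le M}\big|\mathbb E_{|w|\le M}e(\theta uw)\big| .$$

Dirichlet's theorem gives a reduced rational approximation to $\theta$ with denominator $h\le M^2/R_*$ and $\|h\theta\|\le R_*/M^2$. The standard estimate for linear sums bounds the last average by

$$O\big((h^{-1}+M^{-1}+hM^{-2})\log 2h\big).$$

Hence $h\le R_*$. Since $M^2\ge(L/16R)^d$, this contradicts the minor condition.

For the second assertion, apply the first with $R^4$ in place of $R$ to $hf$, for $1\le h\le R^4$, and use the Erdős–Turán inequality. ∎

The next lemma makes a polynomial nearly affine modulo one on a random progression, while preserving irrationality of slopes.

**Lemma 9.** *Let $H\lll L$ be scales, and let $P$ be a real polynomial of degree at most $k$. There is a random pair of integers $(n,q)$ with the following properties, where $x$ is independent and uniform on $[H]$.*

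*(a) The law of $n+qx$ is within $o(1)$ of the uniform law on $[L]$ in total variation.*

*(b) The polynomial $P(n+qt)$ is the sum of an affine function, a polynomial $z\in\mathbb Z[t]$, and a polynomial $\varepsilon$ with $|\varepsilon|,|\varepsilon'|\le1/H$ on $[0,H]$.*

*(c) Suppose $\xi:[L]\to\mathbb R$ is $L^{1/10}$-irrational outside a proportion $\delta$ of points. Then, with probability at least $1-\delta-o(1)$, every number within $H^{-1/2}$ of $q\xi(n+qx)$ is $H^{1/10}$-irrational.*

*The error terms are uniform in $P$ and $\xi$.*

*Proof.* Choose $H\lll R_1\lll R_2\lll M\lll R_3\lll L$. We pass to subprogressions in three stages. Each time we reparametrize, multiply $\xi$ by the step, and discard events of total probability $o(1)$.

*Stage 1.* Suppose the current polynomial has degree $d\ge2$ on $[L']$, and its leading coefficient $\theta$ satisfies $\|h\theta\|\le R_3L'^{-d}$ for some $1\le h\le R_3$. Split $[L']$, apart from a proportion $O(R_3^{-2})$, into progressions of step $h$ and length $L'/R_3^3$. On each one, the leading monomial is an integer monomial plus a monomial bounded by $1/R_3$. Remove both, and repeat.

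After at most $k$ rounds, either $d\le1$ or $\theta$ is $(R_3,L',d)$-minor. The length satisfies $L'\ge L^{1/2}$, and the total step is at most $R_3^k$. At the originally nonexceptional points, the new $\xi$ satisfies $\|h\xi\|\ge L^{-1/5}$ for $1\le h\le R_3$.

*Stage 2.* Pass to a progression of length $M$, with uniform starting point and uniform step $q'\le L'/M^2$. If $d\ge2$, Lemma 8 shows that the new leading coefficient $\theta q'^d$ is $R_2$-irrational with probability $1-o(1)$.

A uniform point of this progression is almost independent of $q'$. So the linear case of Lemma 8 shows that the new $\xi$ is $R_2$-irrational at that point with probability at least $1-\delta-o(1)$.

*Stage 3.* Put $P_j=P^{(j)}/j!$ for the current polynomial $P$. For $2\le j\le d$, its leading coefficient is $\binom dj\theta$. By Lemma 8, outside a proportion $O(k/R_1)$ of $n\in[M]$, all $P_j(n)$ with $2\le j<d$ are $R_1$-irrational. Also, $P_d=\theta$ is $R_2$-irrational if $d\ge2$.

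For such $n$, consider the vector

$$u(n,q)=(P_j(n)q^j)_{2\le j\le d}\pmod 1,\qquad q\in[M^{1/2}],$$

which is empty if $d\le1$. Its discrepancy is at most $H^{-10k^2}$. This follows from the Erdős–Turán–Koksma inequality with frequencies up to $H^{20k^2}$, applying Lemma 8 to the highest nonzero coordinate of each frequency. If $\xi(n)$ is $R_2$-irrational, the same bound holds for $(q\xi(n),u(n,q))$.

Choose $(n,q)$ uniformly among the pairs with

$$\|u_j(n,q)\|\le H^{-3j}\qquad(2\le j\le d).$$

This box has volume at least $H^{-3k^2}$, which is much larger than both the discrepancy and $k/R_1$. So $n$ is almost uniform.

Replacing $n$ by $n+qx$, with $|x|\le H$, replaces $u_j$ by $\sum_{i\ge j}\binom iju_ix^{i-j}$. On the box, this changes $u_j$ by at most $H^{-3j-1}$ modulo one. Enlarging the box by these amounts multiplies its volume by $1+o(1)$. Hence the law of $(n+qx,q)$ is within $o(1)$ of the law of $(n,q)$. This proves (a).

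It also reduces (c) to $x=0$. There it follows from the joint discrepancy bound, because the forbidden values form $O(H^{1/5})$ intervals of total length $O(H^{-1/10})$.

Finally, Taylor's formula and Stage 1 give the decomposition in (b), with $|\varepsilon|\le H^{-2}$ on $[0,H]$. Markov's inequality for polynomials gives $|\varepsilon'|\le2k^2H^{-3}\le1/H$. ∎

### Proof of Theorem 1

**Reduction to flows.** Let $X=\mathsf G/\Lambda$ be a nilmanifold with $\mathsf G$ connected and simply connected, and let $(g^t)$ be an ergodic flow on it. It suffices to show that $g^{a(n)}\Lambda$ equidistributes.

Indeed, a basic nilsequence can be written as $\psi(m)=F(g^mx)$ with such a group $\mathsf G$. Then $\psi(\lfloor t\rfloor)=F(g^{-\{t\}}g^tx)$ is a Riemann-integrable function of $(g^tx,t\bmod1)$. The closure of this orbit is an ergodic nilflow.

**Taylor expansion.** Put $\kappa=\log\log N$. For complex $|z|\le0.9$,

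$$a(N(1+z))=N^\kappa(1+z)^{\kappa+1}\big(1+O(1/\log N)\big).$$

Choose the integer $j$ with $\sigma=j-\kappa\in[1/2,3/2)$. Then $\binom{\kappa+1}{j}\asymp\kappa^{1-\sigma}$. Since $\log(19/9)<1$, Cauchy's estimates give

$$\frac{a^{(j)}(N)}{j!}=N^{-\sigma}\left(\binom{\kappa+1}j+O\Big(\frac{(19/9)^\kappa}{\log N}\Big)\right)=N^{-\sigma+o(1)}.$$

Put $L=N^{(\sigma+1/2)/j}$. The same estimates show that, for $n\in[L]$, the value $a(N+n)$ differs from its degree-$j$ Taylor polynomial $A(n)$ by at most $N^{-1/2+o(1)}$. Since $L=o(N)$, it is enough to prove that $(g^{A(n)}\Lambda)_{n\in[L]}$ equidistributes as $N\to\infty$.

Let $m=\dim\mathsf G$, and let $k$ be a sufficiently large multiple of $\kappa$, depending on $\mathsf G$. Choose scales

$$L\ggg L_0\ggg L_1\ggg\dots\ggg L_m .$$

For a fixed nontrivial horizontal character $\eta$, ergodicity gives $\eta(g^t)=\beta t$ with $\beta\ne0$. The leading coefficient of $\beta A'$ has size $N^{-\sigma+o(1)}$, while $L^{j-1}=N^{\sigma+1/2-o(1)}$. So this coefficient is $(N^{1/4},L,j-1)$-minor. By Lemma 8, $\beta A'(n)$ is $L_0^{1/10}$-irrational for all but $o(L)$ values of $n$.

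Cut $[L]$ into intervals of length $L_0$, and choose one at random. Let $p(t)$ be the corresponding translate of $g^{A(t)}$.

**Straightening the orbit.** In a Mal'cev basis $X_1,\dots,X_m$ adapted to $\Lambda$ and to the lower central series, write

$$p(t)=\exp(P_1(t)X_1)\cdots\exp(P_m(t)X_m).$$

For $i=1,\dots,m$ in turn, apply Lemma 9 to the current $P_i$, with lengths $L_{i-1}$ and $L_i$. Replace $p$ by

$$t\mapsto\exp(-\varepsilon(t)X_i)\,p(n+qt)\,\exp(-z(t)X_i).$$

At integer times, this changes the orbit in $X$ along the chosen progression by $o(1)$. Modulo the subgroup generated by the later basis vectors, $X_i$ is central. So the earlier coordinates stay affine, and the $i$th becomes affine. All coordinates remain polynomials of degree $O(\kappa)$.

At integer times, the derivative $(\eta\circ p)'$ becomes

$$q\,(\eta\circ p)'(n+qt)+O_\eta(1/L_i)\pmod1 .$$

By Lemma 9(c), it is $L_i^{1/10}$-irrational at a random point with probability $1-o(1)$.

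At the end, all coordinates of $p$ are affine. So $p$ is a polynomial sequence adapted to the fixed lower central series. For each fixed $\eta\ne0$, with probability $1-o(1)$ the slope of $\eta\circ p$ is at distance at least $L_m^{-1/5}$ from $\mathbb Z$.

We now apply the Green–Tao theorem [GT, Theorem 2.9]. For each $\delta>0$, it provides a constant $M=M(\delta,X)$ with the following property. If $(p(n)\Lambda)_{n\in[L_m]}$ is not $\delta$-equidistributed, then some nontrivial $\eta$ with $|\eta|\le M$ has slope within $M/L_m$ of $\mathbb Z$.

There are only finitely many such $\eta$. So the final orbit is $\delta$-equidistributed with probability $1-o(1)$. By Lemma 9(a), the average of a Lipschitz function over the original orbit is, up to $o(1)$, the expectation of its average over the final orbit. Letting $\delta\to0$ completes the proof. ∎

## References

[Au] T. Austin, *Multiple recurrence and the structure of probability-preserving systems*, thesis, UCLA, 2010.

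[BC] J. Briët, D. Castro-Silva, *On the threshold for Szemerédi's theorem with random differences*, Electron. J. Combin. 31 (2024).

[BP] J. Brüdern, A. Perelli, *Goldbach numbers in sparse sequences*, Ann. Inst. Fourier 48 (1998).

[Da] G. Dahia, *Szemerédi's theorem with random differences and arithmetic Kakeya*, arXiv:2610.18859.

[DMW] L. Daskalakis, M. Mirek, M. Wierdl, *Pointwise ergodic theorems along sequences of intermediate growth*, arXiv:2609.13626.

[FMK] A. Ferré Moragues, A. Koutsogiannis, *Furstenberg systems of certain sequences of superpolynomial growth*, arXiv:2510.11957.

[Fr09] N. Frantzikinakis, *Equidistribution of sparse sequences on nilmanifolds*, arXiv:0810.4661.

[Fr10] N. Frantzikinakis, *Multiple recurrence and convergence for Hardy sequences of polynomial growth*, arXiv:0903.0042.

[Fr16] N. Frantzikinakis, *Some open problems on multiple ergodic averages*, arXiv:1103.3808.

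[Fr23] N. Frantzikinakis, *Joint ergodicity of sequences*, arXiv:2102.09967.

[FJLW] N. Frantzikinakis, M. Johnson, E. Lesigne, M. Wierdl, *Powers of sequences and convergence of ergodic averages*, Ergodic Theory Dynam. Systems 30 (2010).

[FK] N. Frantzikinakis, B. Kuca, *Degree lowering for ergodic averages along arithmetic progressions*, arXiv:2212.09819.

[FLW] N. Frantzikinakis, E. Lesigne, M. Wierdl, *Random differences in Szemerédi's theorem and related results*, J. Anal. Math. 130 (2016).

[Fu] H. Furstenberg, *Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions*, J. Anal. Math. 31 (1977).

[GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[HK] B. Host, B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).

[Ka71] A. A. Karatsuba, *Estimates for trigonometric sums by Vinogradov's method, and some applications*, Proc. Steklov Inst. Math. 112 (1971).

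[Ka93] A. A. Karatsuba, *Basic Analytic Number Theory*, Springer, 1993.

[KL] D. Kerr, H. Li, *Ergodic Theory: Independence and Dichotomies*, Springer, 2016.

[Le] A. Leibman, *Convergence of multiple ergodic averages along polynomials of several variables*, Israel J. Math. 146 (2005).

[OA] OpenAI, *Rokhlin's multiple-mixing problem for one transformation*, preprint, 2026, github.com/openai/math.
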